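\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ai}{\mathcal{A}_2}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumpt}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\title{Multifractality of the KPZ polymer endpoint for a frozen Brownian initial profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The endpoint of a long directed polymer in $1+1$ dimensions lies at the maximizer of the initial profile plus the Airy$_2$ process minus a parabola. Its law has a density for the flat profile, and also after averaging over Brownian profiles. We prove that for a fixed realization of a Brownian profile the law is singular and multifractal. We determine its $L^q$ spectrum for all $q>0$ and the Hausdorff dimensions of the associated level sets. The correlation dimension is explicit and varies continuously with the diffusion coefficient of the profile. It equals $1/2$ for stationary growth, and also for the position of a directed geodesic given the past of the directed landscape.
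\end{abstract}

\section{Introduction}
At large times, one-dimensional growth in the Kardar-Parisi-Zhang (KPZ) class reduces to a variational problem. If $f$ is the rescaled initial profile, the rescaled height at the origin is distributed as
\begin{equation}\label{eqVar}
\max_{x\in\R}\{f(x)+\Ai(x)-x^2\},
\end{equation}
where $\Ai$ is the Airy$_2$ process~\cite{CLW16,MQR21}. The maximizer $Z_f$ is the endpoint of the associated directed polymer. Its law $\mu_f$ describes which part of the initial profile determines the height. It is also the linear response of the surface: adding $\e\varphi$ to $f$ changes the mean of (\ref{eqVar}) by $\e\int\varphi\,d\mu_f+o(\e)$.

For $f=0$ the measure $\mu_f$ has an explicit density~\cite{MFQR13}. Homogeneous random initial data lead to $f=\sqrt2\sigma B$, with $B$ a two-sided Brownian motion and $\sigma=1$ for stationary growth~\cite{CFS18}. The average of $\mu_f$ over $B$ again has a density, which for $\sigma=1$ is the KPZ scaling function~\cite{PS04,LD17,Pim22}. Much less is known when one rough profile is kept fixed and only the growth is repeated. The maximizer is unique~\cite{Pim14}, but to our knowledge it has been open whether $\mu_f$ then has a density, and no exponent for its fine structure was available.

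We answer both questions. For almost every realization of $B$, the measure $\mu_f$ is singular, and its mass near a point $x$ scales with an exponent that depends on $x$. Summing over the intervals $I$ of length $r$ in a bounded region, we prove that
\begin{equation}\label{eqIntroLq}
\sum_I\mu_f(I)^q=r^{\tau(q)+o(1)},\qquad 0<q\leq q_c,
\end{equation}
while for $q>q_c$ the exponent is linear in $q$. Here $\tau$ is a nonlinear concave function, given by a persistence problem for Brownian motion, and $2<q_c<\infty$. The points of local dimension $\tau'(q)$ form a set of Hausdorff dimension $q\tau'(q)-\tau(q)$. The correlation dimension is
\begin{equation}\label{eqD2}
\tau(2)=\frac{\pi}{\arccos(-\rho)}-1,\qquad \rho=\frac{\sigma^2}{1+\sigma^2}.
\end{equation}
Thus $\sigma$ changes exponents, and not only scaling functions. Two independent runs from the same stationary profile have their endpoints within distance $r$, in a given bounded region, with probability $r^{1/2+o(1)}$. A bounded density would give order $r$. In Section~\ref{sectGeodesic} we show that the spectrum for $\sigma=1$ also governs the directed geodesic at intermediate times, starting from general initial data.

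The proof is given in Section~\ref{sectSpectrum}. We compare $\mu_f$ with the probability that a Brownian motion stays below the frozen profile. The inputs are the Brownian Gibbs property~\cite{CH14} and the bounded Wiener density of the Airy process~\cite{Dau23}. A first and second moment argument over scales then gives the spectrum. The main new ingredient, proved in Section~\ref{sectExponent}, is that $\tau$ is \emph{convex} as a function of $q/(1+q\sigma^2)$, although it is concave in $q$. This one fact gives the differentiability of $\tau$, the singularity of $\mu_f$, and the bound $q_c>2$. Without the last bound, (\ref{eqD2}) would only describe an average over $B$.

The closest earlier results concern Brownian motion. Mallein and Mi\l o\'s~\cite{MM18} proved that the probability of staying on one side of a frozen Brownian wall decays with a deterministic exponent. They use subadditivity, the FKG inequality and log-concavity, and we use these tools in a similar way. Their exponent concerns a typical point of the wall and is $\tfrac12\tau'(0+)$ in our notation, whereas $\mu_f$ lives on exceptional points. Cator~\cite{Cat12} used cone points of planar Brownian motion to show that two correlated Brownian motions have no common local maximum. The same cone produces (\ref{eqD2}). The multifractal formalism and the freezing at $q_c$ are familiar from multiplicative cascades~\cite{KP76,DS88}, and our second moment construction is of the standard type~\cite[Chapter~10]{MP10}.

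\section{The multifractal spectrum}\label{sectSpectrum}
\subsection{Endpoint law and persistence exponents}
Let $f:\R\to\R$ be continuous with
\begin{equation}\label{eqGrowth}
\limsup_{|x|\to\infty}f(x)/x^2<1.
\end{equation}
Since $\Ai(x)=o(x^2)$ a.s., the maximum in (\ref{eqVar}) is attained. The maximizer $Z_f$ is a.s.\ unique, because the increments of $\Ai$ are locally absolutely continuous with respect to those of Brownian motion~\cite{CH14,Pim14}. We write $\mu_f$ for its law. For random $f$ independent of $\Ai$, this is the conditional law of the maximizer given $f$. Throughout, $B$ and $W$ are independent standard two-sided Brownian motions, $\sigma\in(0,\infty)$ is fixed, and $\rho=\sigma^2/(1+\sigma^2)$.

\begin{assumpt}\label{assumpt}
The random continuous function $f$ satisfies (\ref{eqGrowth}) almost surely. On every compact interval, the law of its increments is absolutely continuous with respect to the law of the increments of $\sqrt2\sigma B$.
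\end{assumpt}

We denote by $\Pb_W$ the probability with respect to $W$ alone. For a continuous function $w$ with $w(0)=0$ set
\begin{equation}
U(h,T;w)=\Pb_W\big(W+w\leq h\text{ on }[0,T]\big),
\end{equation}
and define, for $q>0$,
\begin{equation}\label{eqTheta}
\theta(q)=-\lim_{T\to\infty}\frac{\log\E\big[U(1,T;\sigma B)^q\big]}{\log T},\qquad \tau(q)=2\theta(q)-1.
\end{equation}

\begin{prop}\label{propTau}
The limit (\ref{eqTheta}) exists and is finite. Furthermore:\\
(a) $\tau$ is concave and $C^1$ on $(0,\infty)$, with $\tau(0+)=-1$, $\tau(1)=0$, and $\tau(2)$ given by (\ref{eqD2}).\\
(b) The function $q\mapsto(1+q\sigma^2)^2\tau'(q)$ is nondecreasing.\\
(c) We have $0<\tau(2)\leq\tau'(1)\leq(1+\rho)\tau(2)<1$.\\
(d) There is a finite $q_c\geq1+\rho^{-1/2}$ such that $q\tau'(q)-\tau(q)$ is positive for $q<q_c$ and vanishes at $q_c$.
\end{prop}

Let $\underline d(x)$ and $\overline d(x)$ be the lower and upper limits of $\log\mu_f([x-r,x+r])/\log r$ as $r\to0$. When they agree, we write $d(x)$ for their common value. In what follows $J$ is a compact interval of positive length, and $\D_n(J)$ is the set of closed dyadic intervals of length $2^{-n}$ which meet $J$. We set
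\begin{equation}
\Sigma_n(q,J)=\sum_{I\in\D_n(J)}\mu_f(I)^q.
\end{equation}

\begin{thm}\label{thmMain}
Let $f$ satisfy Assumption~\ref{assumpt}.\\
(a) Almost surely, for all $J$ and all $q>0$,
\begin{equation}
\lim_{n\to\infty}-\frac1n\log_2\Sigma_n(q,J)=
\begin{cases}
\tau(q)&\text{for }q\leq q_c,\\
q\,\tau(q_c)/q_c&\text{for }q\geq q_c.
\end{cases}
\end{equation}
(b) For each $q\in(0,q_c)$, almost surely, for all $J$,
\begin{equation}
\dim_{\rm H}\{x\in J: d(x)=\tau'(q)\}=q\tau'(q)-\tau(q).
\end{equation}
Moreover, almost surely $\underline d(x)\geq\tau'(q_c)>0$ for all $x\in\R$.\\
(c) Almost surely, $d(x)=\tau'(1)$ for $\mu_f$-almost every $x$.
\end{thm}

\begin{cor}\label{corMain}
Under Assumption~\ref{assumpt}, almost surely $\mu_f$ has no atoms and is singular with respect to Lebesgue measure. For every $J$,
\begin{equation}\label{eqTwoReplica}
\mu_f\otimes\mu_f\big(\{(x,y)\in J^2:|x-y|\leq r\}\big)=r^{\pi/\arccos(-\rho)-1+o(1)}\quad\text{as }r\to0.
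\end{equation}
For $\sigma=1$ the exponent is $1/2$, and the dimension $\tau'(1)$ of $\mu_f$ lies in $[1/2,3/4]$.
\end{cor}

Indeed, atoms are excluded by (b), and singularity follows from (c) and $\tau'(1)<1$. For $2^{-n}\leq r<2^{-n+1}$ and $n$ large, the left side of (\ref{eqTwoReplica}) lies between $\Sigma_n(2,J_0)$ and $5\Sigma_n(2,J)$, where $J_0$ is a fixed interval in the interior of $J$. Since $q_c>2$, part (a) applies with exponent $\tau(2)$.

\begin{remark}
The spectrum in (b) is not degenerate. The mean of $\tau'$ over $(0,1)$ is $1$, while $\tau'(1)<1$. So the values $\tau'(q)$, $0<q<q_c$, fill an interval with $1$ in its interior. Also, $\tau(2)$ decreases from $1$ to $0$ as $\sigma$ runs from $0$ to $\infty$. Hence $\sigma$ can be read off from $\mu_f$ on any interval.
\end{remark}

\begin{remark}
For $\sigma=1$ and integer $q$, $\theta(q)$ is the survival exponent of a Brownian prey chased by $q$ Brownian predators~\cite{BG91}. We do not obtain a closed form of $\tau(q)$ for $q\neq1,2$. Negative $q$ are not treated.
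\end{remark}

\subsection{Proof of Theorem~\ref{thmMain}}
The maximizer lies near $x$ if the sum of profile and noise stays below its value at $x$ on both sides of $x$. We turn this into upper and lower bounds on $\mu_f$ which involve only Brownian motion. Moment estimates for the upper bound limit the number of heavy intervals. The lower bound is used to construct many points of large mass.

Put $g=f/\sqrt2$ and $g_x^\pm(y)=g(x\pm y)-g(x)$ for $y\geq0$. For $I=[x,x+2^{-n}]$ and $h_n=n2^{-n/2}$ define
\begin{equation}
R(I)=U(h_n,1;g_x^-)\,U(h_n,1;g_{x+2^{-n}}^+)+\Pb_W\big(\osc_I(W+g)>h_n\big),
\end{equation}
where $\osc_I$ is the maximum minus the minimum over $I$. For $0<r\leq1$ define
\begin{equation}\label{eqQ}
Q(r;w)=\Pb_W\big(W+w\leq0\text{ on }[r,1],\ W(1)+w(1)\leq-1\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
We use Theorem~\ref{thmCompare}, Lemma~\ref{lemMoment} and Theorem~\ref{thmThick} below. The last two are almost sure statements about the increments of $g=\sigma B$ on a compact interval. Therefore they remain true under Assumption~\ref{assumpt}. We apply them to all $J$ with rational endpoints.

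By Theorem~\ref{thmCompare}(a) and Lemma~\ref{lemMoment}, almost surely
\begin{equation}\label{eqUpper}
\Sigma_n(q,J)\leq2^{-n(\tau(q)-o(1))}
\end{equation}
for all $J$ and all rational $q>0$. As $\Sigma_n$ is monotone in $q$ and $\tau$ is continuous, (\ref{eqUpper}) holds for all $q>0$.

Suppose that $\underline d(x)\leq\beta$ and let $\e>0$. For infinitely many $n$, the point $x$ is within distance $2^{-n}$ of a dyadic interval $I$ of length $2^{-n}$ with $\mu_f(I)\geq2^{-n(\beta+\e)}$. By (\ref{eqUpper}), a bounded region contains at most $2^{n(q\beta+q\e-\tau(q)+o(1))}$ such intervals. Covering by their triples gives, for all $q>0$ and all $\beta$,
\begin{equation}\label{eqDimUpper}
\dim_{\rm H}\{x\in J:\underline d(x)\leq\beta\}\leq q\beta-\tau(q),
\end{equation}
where the set is empty if the right side is negative. With $q=q_c$ we get the last claim in (b), since $\tau'(q_c)=\tau(q_c)/q_c>0$.

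Next fix $q\in(0,q_c)$, and set $\alpha=\tau'(q)$ and $\lambda=q\alpha-\tau(q)>0$. Let $\nu$ be the measure from Theorem~\ref{thmThick}. By Theorem~\ref{thmCompare}(b), we have $\overline d(x)\leq\alpha$ on the support of $\nu$. Since $\nu$ has finite $s$-energy for all $s<\lambda$, it gives no mass to sets of Hausdorff dimension less than $\lambda$~\cite[Chapter~4]{MP10}. By (\ref{eqDimUpper}) it gives no mass to $\{\underline d\leq\alpha-\e\}$, for any $\e>0$. Hence $\nu$ is carried by $\{d=\alpha\}$, and this set has dimension at least $\lambda$ in $J$. The opposite bound is (\ref{eqDimUpper}). This proves (b).

The upper bound on $\Sigma_n$ in (a) is (\ref{eqUpper}) for $q\leq q_c$. For $q>q_c$ it follows from $\Sigma_n(q,J)\leq\Sigma_n(q_c,J)^{q/q_c}$. For the lower bound take a rational $p\in(0,q_c)$, and let now $\alpha=\tau'(p)$ and $\lambda=p\alpha-\tau(p)$. Apply (b) to an interval $J_0$ in the interior of $J$. Given $\e>0$, there is an $n_0$ such that
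\begin{equation}
\{x\in J_0:\mu_f([x-2^{-n},x+2^{-n}])\geq2^{-n(\alpha+\e)}\text{ for all }n\geq n_0\}
\end{equation}
has Hausdorff dimension, and hence lower box dimension, larger than $\lambda-\e$. For all large $n$ this set meets at least $2^{n(\lambda-\e)}$ intervals of $\D_n(J)$. Each of them, or one of its two neighbors, has mass at least $\frac13 2^{-n(\alpha+\e)}$. Therefore, for every $q>0$,
\begin{equation}
\liminf_{n\to\infty}\frac1n\log_2\Sigma_n(q,J)\geq p\tau'(p)-\tau(p)-q\tau'(p).
\end{equation}
Letting $p\to\min\{q,q_c\}$ gives (a).

Part (c) follows from the differentiability of $\tau$ at $1$ by the usual argument~\cite{Nga97}. Put $D=\tau'(1)$ and let $3I$ be the union of $I$ and its two neighbors. By (\ref{eqUpper}), the intervals $I\in\D_n(J)$ with $\mu_f(I)\leq2^{-n(D+\e)}$ have total mass at most
\begin{equation}
2^{-n[(D+\e)(1-q)+\tau(q)-o(1)]}\qquad\text{for }q<1.
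\end{equation}
Those with $\mu_f(3I)\geq2^{-n(D-\e)}$ have total mass at most
\begin{equation}
2^{n(D-\e)(q-1)}\sum_{I\in\D_n(J)}\mu_f(3I)^q\leq2^{-n[\tau(q)-(D-\e)(q-1)-o(1)]}\qquad\text{for }q>1.
\end{equation}
Since $\tau(q)=D(q-1)+o(|q-1|)$, both bounds are summable in $n$ if $q$ is close to $1$. For $x\in I$ we have $I\subset[x-2^{-n},x+2^{-n}]\subset3I$. The Borel-Cantelli lemma for $\mu_f$ now gives (c).
\end{proof}

We turn to the comparison with Brownian motion. Let $X(x)=(\Ai(x)-x^2)/\sqrt2$, and let $X_2<X$ be the second curve of the parabolic Airy line ensemble, also divided by $\sqrt2$. We use two known facts, valid for every compact interval $K=[a,b]$.
\begin{itemize}
\item The law of $X-X(a)$ on $K$ has a bounded density with respect to that of $W-W(a)$~\cite{Dau23}.
\item Given $X_2$ and the values of $X$ outside $(a,b)$, the process $X$ on $K$ is a standard Brownian bridge from $X(a)$ to $X(b)$, conditioned to stay above $X_2$~\cite{CH14}.
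\end{itemize}

\begin{thm}\label{thmCompare}
Let $f$ be a deterministic continuous function satisfying (\ref{eqGrowth}). For every $J$ there are constants $C=C(J)$ and $c=c(J,f)>0$ such that:\\
(a) $\mu_f(I)\leq CR(I)$ for all $n\geq1$ and $I\in\D_n(J)$.\\
(b) $\mu_f([x-r,x+r])\geq c\,Q(r;g_x^+)\,Q(r;g_x^-)$ for all $x\in J$ and $r\in(0,1]$.
\end{thm}

\begin{proof}
Let $K=[a,b]$ be the set of points within distance $2$ of $J$. Note that $Z_f$ is the maximizer of $S=g+X$.

(a) Suppose that $Z_f\in I=[x,x']$ and $\osc_IS\leq h_n$. Then $S(x-y)-S(x)\leq h_n$ and $S(x'+y)-S(x')\leq h_n$ for all $y\in[0,1]$. These events, and the event $\{\osc_IS>h_n\}$, depend only on the increments of $X$ on $K$. So we may replace $X$ by $W$ at the cost of a constant factor. The two one-sided events then become independent, which gives (a).

(b) Put $H=\osc_Kg$, and let $w$ be one of $g_x^\pm$. Let $E$ be the event in (\ref{eqQ}), and let $E'=E\cap\{W\geq-H-3\text{ on }[0,1]\}$. We first show that
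\begin{equation}\label{eqFloor}
\Pb_W(E')\geq c_0\,Q(r;w),\qquad c_0=\Pb\big(\max\nolimits_{[0,1]}|W|\leq1\big).
\end{equation}
Let $\zeta$ be the hitting time of $-H-2$ by $W$. On $\{\zeta\geq1\}$ the events $E$ and $E'$ coincide. The event $E\cap\{\zeta<1\}$ is contained in $\{\zeta<1,\ W+w\leq0\text{ on }[r,1]\cap[0,\zeta]\}$. Given the latter event, $W$ remains in $[-H-3,-H-1]$ during $[\zeta,1]$ with probability at least $c_0$, by the strong Markov property. In that case $W+w\leq-1$ on $[\zeta,1]$, and $E'$ occurs. This proves (\ref{eqFloor}).

Now condition on the $\sigma$-field $\mathcal F$ generated by $X_2$ and by $X$ outside $(a,b)$. Set
\begin{equation}
V=H+4+\max\Big\{\max_KX_2,\ \sup_{y\notin(a,b)}S(y)-\min_Kg\Big\}.
\end{equation}
Consider the event that
\begin{enumerate}
\item[(i)] $v:=X(x)\in[V,V+1]$,
\item[(ii)] for both signs, $X(x\pm\cdot)-v$ belongs to the event $E'_\pm$ defined with $w=g_x^\pm$,
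\item[(iii)] $X_2<X<v+g(x)-g$ on $[a,x-1]\cup[x+1,b]$.
\end{enumerate}
On this event $X>X_2$ on $K$, and $S(y)\leq S(x)$ whenever $|y-x|\geq r$. So $Z_f\in[x-r,x+r]$ almost surely. By the Gibbs property, the conditional probability of the event is at least its probability under the unconditioned bridge. The latter equals
\begin{equation}\label{eqBridge}
\frac1{k}\int_V^{V+1}dv\;\prod_\pm\E_W\Big[\mathbf 1_{E'_\pm}\,k_\pm\big(x,v,v+W(1)\big)\Big].
\end{equation}
Here $k$ is the heat kernel from $(a,X(a))$ to $(b,X(b))$. Further, $k_+(x,v,z)$ is the heat kernel from $(x+1,z)$ to $(b,X(b))$, killed on leaving the open corridor in (iii). The kernel $k_-(x,v,z)$ is defined likewise between $(a,X(a))$ and $(x-1,z)$.

On $E'_\pm$ the value $z=v+W(1)$ satisfies
\begin{equation}\label{eqCompact}
v-H-3\leq z\leq v+g(x)-g(x\pm1)-1.
\end{equation}
By the choice of $V$, the corridor has positive width and contains both endpoints. Its boundaries are continuous, so $k_\pm>0$. The kernels are lower semicontinuous in $(x,v,z)$, by Fatou's lemma, since the corridor is open. The conditions $x\in J$, $v\in[V,V+1]$ and (\ref{eqCompact}) define a compact set of parameters. Hence $k_\pm$ are bounded below on it by a positive $\mathcal F$-measurable number, which does not depend on $r$. We insert this bound and (\ref{eqFloor}) into (\ref{eqBridge}) and take the expectation.
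\end{proof}

\begin{lem}\label{lemMoment}
Let $g=\sigma B$ and $q>0$. Almost surely, $\sum_{I\in\D_n(J)}R(I)^q\leq2^{-n(\tau(q)-o(1))}$.
\end{lem}

\begin{proof}
The two factors $U$ in $R(I)$ are independent. By scaling, each is distributed as $U(1,2^n/n^2;\sigma B)$. By Jensen's inequality, the $q$th moment of the last term in $R(I)$ is at most
\begin{equation}
\Pb\big(\osc_I(W+\sigma B)>h_n\big)^{\min\{q,1\}}\leq Ce^{-cn^2}.
\end{equation}
So $\E[R(I)^q]\leq2^{-n(2\theta(q)-o(1))}$. There are $O(2^n)$ intervals, and the claim follows from Markov's inequality and the Borel-Cantelli lemma.
\end{proof}

To construct points of large mass we split the persistence event into blocks of scales. For $0<s<t$ and continuous $w$, let $Y(s,t;w)$ be the $\Pb_W$-probability that
\begin{equation}\label{eqY}
\begin{aligned}
(W+w)(y)-(W+w)(s)&\leq\sqrt s\qquad\text{for all }y\in[s,t],\\
(W+w)(t)-(W+w)(s)&\leq\sqrt s-\sqrt t.
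\end{aligned}
\end{equation}
In words, a path which starts at depth $\sqrt s$ below zero stays below zero and ends at depth at least $\sqrt t$. The number $Y(s,t;w)$ is positive and depends only on the increments of $w$ on $[s,t]$. It is upper semicontinuous in $w$, because the conditions (\ref{eqY}) are closed. Independence of increments gives
\begin{equation}\label{eqSuper}
Y(s,u;w)\geq Y(s,t;w)\,Y(t,u;w),\qquad s<t<u.
\end{equation}
By scaling, $Y(s,t;\sigma B)$ has the law of $Y_{t/s}$, where $Y_T:=Y(1,T;\sigma B)$. Lemma~\ref{lemBlocks} below shows that
\begin{equation}\label{eqYmoment}
\E\big[Y_{2^j}^{\,q}\big]=2^{-j(\theta(q)+o(1))}\qquad\text{as }j\to\infty.
\end{equation}
Recall that the $s$-energy of a measure $\nu$ is $\mathcal E_s(\nu)=\iint|x-y|^{-s}\nu(dx)\nu(dy)$.

\begin{thm}\label{thmThick}
Let $g=\sigma B$, $q\in(0,q_c)$, $\alpha=\tau'(q)$ and $\lambda=q\alpha-\tau(q)$. Almost surely there is a nonzero finite measure $\nu$ on $J$ such that $\mathcal E_s(\nu)<\infty$ for all $s<\lambda$, and such that for every $x$ in its support
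\begin{equation}\label{eqThick}
Q(r;g_x^\pm)\geq r^{\alpha/2+o(1)}\qquad\text{as }r\to0.
\end{equation}
\end{thm}

\begin{proof}
\emph{One block.} Put $\xi_j=-j^{-1}\log_2Y_{2^j}$, and let $\widehat\Pb_j$ have density proportional to $Y_{2^j}^{\,q}$. By (\ref{eqYmoment}), for $|t|<q$,
\begin{equation}
j^{-1}\log_2\widehat\E_j\big[2^{-jt\xi_j}\big]\to\theta(q)-\theta(q+t).
\end{equation}
Since $\theta$ is differentiable, the exponential Chebyshev inequality gives $\xi_j\to\theta'(q)=\alpha/2$ in $\widehat\Pb_j$-probability. Undoing the tilt,
\begin{equation}
\Pb(|\xi_j-\alpha/2|\leq\e)\geq2^{-j(\theta(q)-q\alpha/2+q\e+o(1))}.
\end{equation}
Here $\theta(q)-q\alpha/2=(1-\lambda)/2$, and $\lambda\leq1$ because $\theta$ is concave with $\theta(0+)=0$. So there are $j_0\geq2$ and positive numbers $\e_j\to0$ with
\begin{equation}\label{eqPi}
\pi_j:=\Pb\big(Y_{2^j}\geq2^{-j(\alpha/2+\e_j)}\big)\geq2^{-j((1-\lambda)/2+\e_j)}\qquad\text{for }j\geq j_0.
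\end{equation}

\emph{Good points.} Let $r_j=2^{-j(j+1)/2}$, so that $r_0=1$ and $r_{j-1}/r_j=2^j$. Call $x$ $j$-good if
\begin{equation}
Y(r_j,r_{j-1};g_x^\pm)\geq2^{-j(\alpha/2+\e_j)}\quad\text{for both signs}.
\end{equation}
This event has probability $\pi_j^2$. It depends only on the increments of $g$ in the two intervals which form $\{y:r_j\leq|y-x|\leq r_{j-1}\}$. The set of $j$-good points is closed.

Suppose that $x$ is $j$-good for all $j>m$, and let $w$ be one of $g_x^\pm$. We claim that (\ref{eqThick}) holds. Put $\Delta_j=w(r_{j-1})-w(r_j)$. The second condition in (\ref{eqY}) gives
\begin{equation}
Y(r_j,r_{j-1};w)\leq\exp\big(-(\Delta_j)_+^2/(2r_{j-1})\big),
\end{equation}
so that $\Delta_j\leq C\sqrt{jr_{j-1}}$ for $j>m$. Summing over $j>n$, we get $w(r_n)\leq C\sqrt{nr_n}$ for $n>m$. Thus $W(r_n)+w(r_n)\leq-\sqrt{r_n}$ has $\Pb_W$-probability at least $e^{-C'n}$. This event and the events (\ref{eqY}) for the blocks $j=n,\dots,1$ are independent, and together they imply the event in (\ref{eqQ}). Hence
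\begin{equation}
Q(r_n;w)\geq e^{-C'n}\prod_{j=1}^nY(r_j,r_{j-1};w)\geq r_n^{\alpha/2+o(1)},
\end{equation}
where the first $m$ factors contribute a positive constant. Now $Q$ is increasing in $r$, and $\log r_n/\log r_{n-1}\to1$. The claim follows.

\emph{Second moment.} Fix $m\geq j_0$. For $N>m$ let $G_N$ be the set of $x\in J$ which are $j$-good for $m<j\leq N$. Put
\begin{equation}
P_N=\prod_{j=m+1}^N\pi_j^2,\qquad\nu_N(dx)=P_N^{-1}\mathbf 1_{G_N}(x)\,dx.
\end{equation}
Then $\E\nu_N(J)=|J|$. If $|x-y|\geq2r_m$, the events $x\in G_N$ and $y\in G_N$ are independent. Otherwise let $k>m$ be such that $2r_k\leq|x-y|<2r_{k-1}$. The conditions at $y$ with $j>k$ involve only $[y-r_k,y+r_k]$. The distance from $x$ to any point of this interval lies in $[r_k,3r_{k-1}]\subset[r_k,r_{k-2}]$. So these conditions are independent of the conditions at $x$ with $j\notin\{k-1,k\}$. We drop all other conditions and use (\ref{eqPi}). For every $\e>0$ this gives
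\begin{equation}\label{eqPair}
\frac{\Pb(x,y\in G_N)}{P_N^2}\leq\frac1{\pi_{k-1}^2\pi_k^2}\prod_{j=j_0}^k\frac1{\pi_j^2}\leq2^{(1-\lambda+o(1))k^2/2}\leq C_\e|x-y|^{-(1-\lambda)-\e},
\end{equation}
with $C_\e$ independent of $m$ and $N$. Integrating (\ref{eqPair}), we obtain
\begin{equation}
\Var\nu_N(J)\leq Cr_m^{\lambda/2},\qquad\E\,\mathcal E_s(\nu_N)\leq C_s\quad\text{for }0<s<\lambda,
\end{equation}
again with constants independent of $m$ and $N$.

Choose positive $s_i\uparrow\lambda$, and let $A_N$ be the event that
\begin{equation}
\tfrac12|J|\leq\nu_N(J)\leq2|J|\quad\text{and}\quad\sum_{i\geq1}2^{-i}\mathcal E_{s_i}(\nu_N)/C_{s_i}\leq m.
\end{equation}
Then $\Pb(A_N)\geq1-C'r_m^{\lambda/2}-1/m$, and with at least this probability $A_N$ occurs for infinitely many $N$. In that case let $\nu$ be a weak limit of $\nu_N$ along a subsequence of these $N$. It is nonzero, and its energies are finite by lower semicontinuity. The sets $G_N$ are closed and decreasing, so $\nu$ is supported on $\bigcap_NG_N$, where (\ref{eqThick}) holds. Letting $m\to\infty$ completes the proof.
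\end{proof}

\section{The moment exponent}\label{sectExponent}
In this section we prove Proposition~\ref{propTau} and (\ref{eqYmoment}). We write $U_T=U(1,T;\sigma B)$, and $\Phi$ is the standard normal distribution function.

\begin{lem}\label{lemBlocks}
The limit (\ref{eqTheta}) exists and is finite, and (\ref{eqYmoment}) holds. The function $\theta$ is nonnegative and concave, $\theta(0+)=0$, and $\theta(q)/q\to0$ as $q\to\infty$.
\end{lem}

\begin{proof}
Let $a_q(T)=\E[Y_T^q]>0$. By (\ref{eqSuper}), independence and scaling, $a_q(TT')\geq a_q(T)a_q(T')$. By Fekete's lemma, $-j^{-1}\log_2a_q(2^j)$ converges to its infimum over $j$.

The two conditions in (\ref{eqY}) define decreasing events for $W$, and their $\Pb_W$-probabilities are decreasing functions of $B$. For $(s,t)=(1,T)$, the first probability has the law of $U_{T-1}$. The second is at least $\Phi(-1-\sigma N)$, where $N=(B(T)-B(1))/\sqrt{T-1}$ is standard normal. We apply the FKG inequality for Brownian motion~\cite{Bar05}, first to $W$ and then to $B$. This gives
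\begin{equation}
\E\big[\Phi(-1-\sigma N)^q\big]\,\E[U_{T-1}^q]\leq a_q(T)\leq\E[U_{T-1}^q].
\end{equation}
Since $U_T$ is monotone in $T$, the limit (\ref{eqTheta}) exists and (\ref{eqYmoment}) holds. Concavity follows from H\"older's inequality.

The infimum property gives $0\leq\theta(q)\leq-\log_2\E[Y_2^q]$. As $Y_2>0$, the right side tends to $0$ as $q\to0$. For any $L$, with positive probability $\sigma B(y)-\sigma B(1)\leq\frac12-L(y-1)$ on $[1,2]$. On this event $Y_2$ is close to $1$ if $L$ is large. So the essential supremum of $Y_2$ is $1$, and $q^{-1}\log\E[Y_2^q]\to0$ as $q\to\infty$.
\end{proof}

The next lemma is the reverse concavity announced in the introduction. Let $\gamma_N$ be the standard Gaussian measure on $\R^N$. We use three classical facts.
\begin{itemize}
\item If $A\subset\R^N$ is convex with $0<\gamma_N(A)<1$, then $h\mapsto\Phi^{-1}(\gamma_N(A-h))$ is concave. This is Ehrhard's inequality~\cite{Ehr83} applied to translates of $A$.
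\item The same function is $1$-Lipschitz. This is the Neyman-Pearson lemma for a Gaussian shift.
\item If a probability measure has density proportional to $e^{-V}$, with $V\in C^2$ and $\nabla^2V>0$, then $\Var F\leq\E\langle(\nabla^2V)^{-1}\nabla F,\nabla F\rangle$ for square integrable $F\in C^1$. This is the Brascamp-Lieb inequality~\cite{BL76}.
\end{itemize}

\begin{lem}\label{lemConvex}
The exponent $\theta(q)$ is a convex function of $u=q/(1+q\sigma^2)$.
\end{lem}

\begin{proof}
Fix $T$ and let $N=2^m$. Define $U_{T,m}$ as $U_T$, but with the constraint imposed only at the times $iT/N$, $1\leq i\leq N$. If $b\in\R^N$ is the vector of normalized increments of $B$ between these times, then $b$ has law $\gamma_N$, and
\begin{equation}
U_{T,m}=\gamma_N(A-\sigma b),\qquad A=\Big\{z:\sqrt{T/N}\,(z_1+\dots+z_i)\leq1\text{ for all }i\Big\}.
\end{equation}
The set $A$ is convex. So $G(b)=-\Phi^{-1}(\gamma_N(A-\sigma b))$ is smooth, convex and $\sigma$-Lipschitz.

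The function $\chi(t)=\frac12(t+\sqrt{1+t^2})$ is smooth, positive and convex, with $0<\chi'<1$. Put $F_m=\frac12\chi(G)^2$ and $v=\nabla(\chi\circ G)$. Then
\begin{equation}
|v|\leq\sigma,\qquad\nabla F_m=\chi(G)\,v,\qquad\nabla^2F_m\geq vv^{\mathsf T}.
\end{equation}
Let $\Psi_m(q)=-\log\E[e^{-qF_m}]$, and let $\E_q$ and $\Var_q$ refer to the probability measure proportional to $e^{-qF_m}\gamma_N$. Its potential has Hessian at least $\mathrm{Id}+qvv^{\mathsf T}$. By the Brascamp-Lieb inequality,
\begin{equation}
-\Psi_m''(q)=\Var_qF_m\leq\E_q\bigg[\frac{2F_m|v|^2}{1+q|v|^2}\bigg]\leq\frac{2\sigma^2}{1+q\sigma^2}\,\Psi_m'(q).
\end{equation}
This says that $(1+q\sigma^2)^2\Psi_m'(q)=d\Psi_m/du$ is nondecreasing. So $\Psi_m$ is convex in $u$.

As $m\to\infty$, $U_{T,m}$ decreases to $U_T\in(0,1)$, and $F_m$ increases to $F=\frac12\chi(-\Phi^{-1}(U_T))^2$. Therefore $\Psi(q)=-\log\E[e^{-qF}]$ is convex in $u$ as well. Both $\frac12\chi(t)^2$ and $-\log\Phi(-t)$ are bounded for $t\leq0$, and both are asymptotic to $t^2/2$ as $t\to\infty$. So for each $\e\in(0,1)$ there is a constant $C_\e$, independent of $T$, with
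\begin{equation}\label{eqFU}
C_\e^{-1}U_T^{1+\e}\leq e^{-F}\leq C_\e U_T^{1-\e}.
\end{equation}
Being concave, $\theta$ is continuous on $(0,\infty)$. Thus (\ref{eqFU}) gives $\Psi(q)/\log T\to\theta(q)$, and convexity passes to the limit.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propTau}]
By concavity in $q$, the left derivative of $\tau$ is at least its right derivative. By convexity in $u$ the reverse inequality holds. So $\tau$ is differentiable, and hence $C^1$. Lemma~\ref{lemConvex} is then statement (b).

The reflection principle for $W+\sigma B$ gives $\theta(1)=1/2$. With an independent copy $W'$ of $W$,
\begin{equation}
\E[U_T^2]=\Pb\big(W+\sigma B\leq1\text{ and }W'+\sigma B\leq1\text{ on }[0,T]\big).
\end{equation}
The two processes have correlation $\rho$. After a linear change of coordinates, this is the probability that a standard planar Brownian motion stays in a wedge of opening angle $\phi=\arccos(-\rho)$ up to time $T$. It is of order $T^{-\pi/(2\phi)}$~\cite{Spi58,DeB87}. Hence $\tau(2)=\pi/\phi-1$. Together with Lemma~\ref{lemBlocks}, this proves (a).

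Concavity gives $\tau(2)\leq\tau'(1)$. From (b) we get
\begin{equation}
\tau(2)=\int_1^2\tau'(p)\,dp\geq\tau'(1)\int_1^2\frac{(1+\sigma^2)^2}{(1+p\sigma^2)^2}\,dp=\frac{\tau'(1)}{1+\rho}.
\end{equation}
Write $\rho=\sin(\pi\eta/2)$ with $\eta\in(0,1)$. Then $\tau(2)=(1-\eta)/(1+\eta)>0$ and $\rho<2\eta$. Since $(1+2\eta)(1-\eta)<1+\eta$, we have $(1+\rho)\tau(2)<1$. This proves (c).

By concavity, the continuous function $\Lambda(q)=q\tau'(q)-\tau(q)$ is nonincreasing. For $q\geq1$, parts (b) and (c) give $\tau'(q)>0$ and
\begin{equation}
\tau(q)\leq\tau'(q)\int_1^q\frac{(1+q\sigma^2)^2}{(1+p\sigma^2)^2}\,dp=\tau'(q)\,(q-1)\big(1+\rho(q-1)\big).
\end{equation}
Hence $\Lambda(q)\geq\tau'(q)\big(1-\rho(q-1)^2\big)$ for $q\geq1$, and $\Lambda>0$ on $(0,1+\rho^{-1/2})$. On the other hand, $\tau(q)/q$ has derivative $\Lambda(q)/q^2$, is positive at $q=2$, and tends to $0$ at infinity by Lemma~\ref{lemBlocks}. So $\Lambda$ takes negative values. Its first zero is the number $q_c$ in (d).
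\end{proof}

\begin{remark}
In the proof of Lemma~\ref{lemConvex}, concavity in $q$ and convexity in $u$ give $u\,\E F_m\leq\Psi_m(q)\leq q\,\E F_m$. By~\cite[Theorem~1.1]{MM18}, $-\log U_T/\log T$ converges in $L^1$ to a constant $\gamma(\sigma)$. Letting $m\to\infty$ and then $T\to\infty$, and using (\ref{eqFU}), we find $u\gamma(\sigma)\leq\theta(q)\leq q\gamma(\sigma)$. So $\tau'(0+)=2\gamma(\sigma)$, and Theorem~\ref{thmMain}(b) covers all local dimensions strictly between $\tau'(q_c)$ and $2\gamma(\sigma)$.
\end{remark}

\section{The directed geodesic given its past}\label{sectGeodesic}
KPZ growth makes every profile locally Brownian with $\sigma=1$. The spectrum for $\sigma=1$ therefore also arises from initial data which are neither random nor rough.

Let $\mathcal L$ be the directed landscape~\cite{DOV22}. Let $h_0:\R\to\R\cup\{-\infty\}$ be upper semicontinuous, not identically $-\infty$, and such that $h_0(x)\leq C(1+|x|)$. This includes the flat and narrow wedge profiles. For $s\in(0,1)$ put
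\begin{equation}
h_s(x)=\sup_{z\in\R}\{h_0(z)+\mathcal L(z,0;x,s)\}.
\end{equation}
At time $s$, the geodesic from $h_0$ to the point $(0,1)$ is located at the maximizer of $h_s(x)+\mathcal L(x,s;0,1)$. Denote by $\mu^{(s)}$ the conditional law of this position, given the landscape up to time $s$.

\begin{cor}
For every such $h_0$ and every $s\in(0,1)$, the conclusions of Theorem~\ref{thmMain} and Corollary~\ref{corMain} hold for $\mu^{(s)}$ with $\sigma=1$. In particular, $\mu^{(s)}$ is almost surely singular and has correlation dimension $1/2$ on every compact interval of positive length.
\end{cor}

\begin{proof}
Let $t=1-s$. The process $x\mapsto t^{-1/3}\mathcal L(t^{2/3}x,s;0,1)$ is independent of the landscape up to time $s$, and it has the law of $\Ai(x)-x^2$~\cite{DOV22}. So $\mu^{(s)}$ is the image of $\mu_f$ under $x\mapsto t^{2/3}x$, where
\begin{equation}
f(x)=t^{-1/3}h_s(t^{2/3}x).
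\end{equation}
By~\cite[Theorem~1.2]{SV21}, $h_s$ is continuous and its increments on compact intervals are absolutely continuous with respect to those of $\sqrt2B$. By Brownian scaling the same holds for $f$. By~\cite[Corollary~10.7]{DOV22}, almost surely $\mathcal L(z,0;x,s)\leq-(x-z)^2/s+C'\log^2(2+|x|+|z|)$ for all $x,z$, with a random constant $C'$. Thus $h_s$ has a linear upper bound, and $f$ satisfies Assumption~\ref{assumpt} with $\sigma=1$. A dilation does not change local dimensions, Hausdorff dimensions or the $L^q$ spectrum.
\end{proof}

\end{document}
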